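\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\M}{\mathbf{M}}
\DeclareMathOperator{\CR}{CR}
\renewcommand\Im{\operatorname{Im}}
\renewcommand\Re{\operatorname{Re}}

\begin{document}
\title{The four-point function of critical percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the scaling limit of the probability that four given points of the plane belong to the same cluster of critical site percolation on the triangular lattice, and of the probability that they belong in pairs to two different clusters. The limits are sums, over the period lattice of the torus branched at the four points, of integrals of conformal blocks against an explicit product of Gamma functions. The proof uses a version of Smirnov's holomorphic observable with values in a skein algebra.
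\end{abstract}
\maketitle

\section{Introduction}

Let $x_1,x_2,x_3,x_4$ be distinct points of $\bbC$, and let $P^\delta$ be the law of critical site percolation on the triangular lattice of mesh $\delta$. We identify a point with the site nearest to it. For four points on the boundary of a domain, the Cardy--Smirnov formula \cite{Cardy,Smirnov} gives the limit of the crossing probability, and the convergence holds at a power law rate \cite{MNW,BCL}. Our main theorem identifies the limit in the corresponding problem for four interior points.

Write $1234$ for the event that all four points lie in one open cluster. Write $12|34$ for the event that $x_1,x_2$ lie in one open cluster and $x_3,x_4$ in another. We normalize by $p_\delta=P^\delta(0\leftrightarrow1)$.

Choose $\tau$ in the upper half-plane so that a M\"obius map sends the four points, in order, to $\wp(\frac\tau2)$, $\wp(\frac{1+\tau}2)$, $\wp(\frac12)$ and $\infty$. Here $\wp$ is the Weierstrass function of $\Lambda=\bbZ+\tau\bbZ$. A vector $\gamma\in\Lambda$ is \emph{primitive} if it belongs to a positively oriented basis $(\gamma,\gamma')$, and we then put $\tau_\gamma=\gamma'/\gamma$. Let $q=e^{i\pi\tau}$, let $\eta$ be the Dedekind function, and define
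\begin{align}
C(\mu)&=\frac{2^{13/9}\,\Gamma(\frac13)}{3\,\Gamma(\frac23)}\prod_{\pm}
\frac{\Gamma(\frac13\pm\mu)\,\Gamma(\frac34\pm\frac34\mu)}{\Gamma(\frac23\pm\mu)\,\Gamma(\frac14\pm\frac34\mu)},\label{eq:C}\\
B(\mu,\tau)&=e^{-\frac{3\pi}4\mu^2\Im\tau}\,H(\mu,q)\,H(\mu,\bar q),\notag\\
I_k(\tau)&=|\eta(\tau)|^{-8/3}\int_{\bbR+iy}e^{i\pi k\mu}\,C(\mu)\,B(\mu,\tau)\,d\mu,\qquad k=0,1,2,\dots\notag
\end{align}
The conformal block $H$ is the power series in $q^2$ defined by the recursion \eqref{eq:rec}--\eqref{eq:H} below. The height $y$ is any number that is large enough in terms of $\tau$. Convergence of the series and of the integral is part of our result.

\begin{theorem}\label{thm:main}
Let $\Pi=\prod_{i<j}|x_i-x_j|^{-5/72}$. Then
\begin{align*}
\lim_{\delta\to0}\frac{P^\delta(1234)}{p_\delta^2}&=\Pi\Big(I_0(\tau)+\sum_{\gamma}\sum_{k\ge1}(-1)^kI_{2k}(\tau_\gamma)\Big),\\
\lim_{\delta\to0}\frac{P^\delta(12|34)}{p_\delta^2}&=\Pi\sum_{\gamma\in1+2\Lambda}\ \sum_{k\ge1}\Big(\cos\frac{2\pi k}3-(-1)^k\Big)I_{2k}(\tau_\gamma).
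\end{align*}
Here $\gamma$ ranges over primitive vectors, with $\gamma$ and $-\gamma$ both counted. The sums converge absolutely.
\end{theorem}

The proof gives the limiting probability of each topological pattern of separating interfaces; see \eqref{eq:Ik}. It also gives a probabilistic meaning to $I_0$, with the following consequence.

\begin{theorem}\label{thm:crossing}
The function $I_0$ is invariant under $\mathrm{SL}_2(\bbZ)$.
\end{theorem}

In the language of physics, this is the crossing symmetry of a four-point function of Liouville theory at central charge zero. Ribault and Santachiara \cite{RS} found such symmetry numerically for central charges $c\le1$.

The existence and conformal covariance of limiting connection probabilities were proved by Camia \cite{Camia}, building on \cite{GPS}. Covariance determines the two- and three-point functions up to constants. The three-point constant was predicted by Delfino and Viti \cite{DV} and established by Ang, Cai, Sun, and Wu \cite{ACSW}. Four is the first number of points for which a whole function remains to be found. Camia and Feng \cite{CF} described its logarithmic behavior when two points merge, and Cai \cite{Cai} treated four boundary points.

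Physicists have studied the interior problem through the conformal bootstrap for the $Q$-state Potts model \cite{PRS,JS,HJS}, in which percolation is the limit $Q\to1$. The recent physics papers \cite{Full,RJS} propose general expansions for loop models, and integrals along shifted contours appear in \cite{Full}. To our knowledge, no formula for the limits in Theorem~\ref{thm:main} had been proved. The lattice sums in our formulas have the same shape as those in Pinson's prediction for the torus \cite{Pinson}.

Our starting point is the form of Smirnov's observable found by Khristoforov and Smirnov \cite{KS}, in which an interface ends at a movable point $z$. We close up the interfaces by an arc passing \emph{over} the plane and take the Kauffman bracket of the resulting link. The Kauffman relation then becomes the discrete Cauchy--Riemann equation. This remains true when the link is recorded in the complement of $x_1,\dots,x_4$. When $z$ is on the boundary of a half-plane, SLE$_6$ provides a second-order differential equation, and holomorphicity carries that equation into the interior. In elliptic coordinates it is a heat equation with periodic coefficients, which we solve by Fourier series.

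Several of these steps have counterparts in conformal field theory. The differential equation is that of \cite{BPZ}, and its elliptic form appears in \cite{Zam,FLNO}. The description of loops by monodromies of a degenerate field comes from \cite{AGGTV,ILT}. For CLE$_4$, Dub\'edat \cite{Dub19} obtained topological laws from holomorphic observables in a different way.

\section{Set-up and notation}\label{sec:setup}

The interfaces between open and closed sites are disjoint simple loops on the dual hexagonal lattice. Let $S=\hat\bbC\setminus\{x_1,\dots,x_4\}$. A simple loop in $S$ is \emph{peripheral} if it separates one $x_i$ from the other three. A loop that is neither contractible nor peripheral is isotopic to the image $\ell_\gamma$ under $\wp$ of a line parallel to a primitive vector $\pm\gamma$. The loop $\ell_\gamma$ separates $x_1,x_2$ from $x_3,x_4$ exactly when $\gamma\in1+2\Lambda$. A \emph{lamination} is either the empty set or a union $\ell_\gamma^j$ of $j\ge1$ parallel copies of some $\ell_\gamma$.

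Put $\zeta=e^{2\pi i/3}$, and let $A$ be one of the numbers $-\zeta^{\pm1}$; the choice is made in Lemma~\ref{lem:CR}. Let $\mathcal A$ be the Kauffman bracket skein algebra of $S$ with parameter $A$, modulo the ideal generated by the peripheral loops. Thus $\mathcal A$ is spanned by links in $S\times[-1,1]$, and $ab$ denotes $a$ stacked above $b$. A crossing equals $A$ times one smoothing plus $A^{-1}$ times the other. A contractible loop has value $-A^2-A^{-2}=1$, and framings can be ignored because $-A^3=1$. The laminations form a basis of $\mathcal A$; see \cite{BP}.

Let $Z_L^\delta$ be $(2p_\delta)^{-2}$ times the probability that no interface is peripheral and that the noncontractible interfaces form the lamination $L$. We will see that $Z^\delta_L$ has a limit $Z_L$, and we write $Z=\sum_LZ_LL$. We use the abbreviations
\[
h=\tfrac5{96},\qquad n=n_\mu=2\cos\pi\mu,\qquad\lambda=\lambda_\mu=\tfrac1{12}-\tfrac34\mu^2 .
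\]
A binomial coefficient with a non-integer entry is zero. We test $Z$ against the following functionals.

\begin{prop}\label{prop:f}
There are linear functionals $f_\mu$ on $\mathcal A$, depending holomorphically on $X=e^{i\pi\mu}$ for $0<|X|<1$, with these properties.
\begin{enumerate}
\item[(i)] $f_\mu(1)=1$ and $f_\mu(\ell_1a)=f_\mu(a\ell_1)=n_\mu f_\mu(a)$.
\item[(ii)] $f_\mu$ is invariant under the Dehn twist along $\ell_1$.
\item[(iii)] Let $\gamma=p+r\tau$ be primitive with $r\ge1$. Then $|f_\mu(\ell_\gamma^j)|\le K^{jr}$, with $K$ locally bounded in $\mu$, and $f_\mu(\ell^j_\gamma)\to\binom j{j/2}$ as $X\to0$.
\end{enumerate}
\end{prop}

For $\mu\notin\bbR$, define $c_{a,b}$ by $c_{0,0}=1$, by $c_{a,b}=0$ if $a<0$ or $b<0$, and otherwise by
\begin{equation}\label{eq:rec}
\big((a-b)^2+\mu(a-b)-\tfrac43b\big)c_{a,b}=-\frac29\sum_{m\ge1,\ l\ge0}m\,\big(c_{a-m-lm,\,b-lm}+c_{a-lm,\,b-m-lm}\big).
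\end{equation}
We set
\begin{equation}\label{eq:H}
H(\mu,q)=\sum_{b\ge0}q^{2b}\lim_{a\to\infty}\frac{c_{a,b}}{c_{a,0}} .
\end{equation}
Lemma~\ref{lem:block} shows that this makes sense. Both theorems of the introduction follow from the next one.

\begin{theorem}\label{thm:general}
For each $t>0$ there is a $y$ such that, whenever $\Im\tau\ge t$ and $\Im\mu\ge y$,
\[
f_\mu(Z)=\Pi\,|\eta(\tau)|^{-8/3}\sum_{m\in\bbZ}C(\mu+2m)\,B(\mu+2m,\tau).
\]
The series converges absolutely, locally uniformly in $\mu$.
\end{theorem}

\begin{remark}
In conformal field theory, $H$ is known as Zamolodchikov's elliptic block \cite{Zam} with central charge $0$, external weights $h$, and internal weight $(9\mu^2-1)/24$. We do not use this identification.
\end{remark}

\begin{remark}
The three-point formula of \cite{ACSW} enters only in Section~\ref{sec:constant}, where it is used to evaluate $C$. As a check on \eqref{eq:C}, one finds $2\cdot16^{-5/48}C(\frac12)/C(\frac13)=(1.0220\ldots)^2$, the square of the Delfino--Viti constant.
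\end{remark}

The letter $K$ denotes a constant that may change from line to line. We write $\CR(x,D)$ for the conformal radius of $D$ at $x$. Derivatives in complex variables are Wirtinger derivatives. Those in $x_i$ and $\tau$ are taken in the sense of distributions.

\section{Preliminaries}

\subsection{The skein algebra}

\begin{proof}[Proof of Proposition~\ref{prop:f}]
Put $\omega=A^2$ and identify $p+r\tau$ with $(p,r)$. If $d=\det(v,v')=\pm1$, then
\begin{equation}\label{eq:prod}
\ell_v\ell_{v'}=\omega^{-d}\ell_{v+v'}+\omega^{d}\ell_{v-v'},
\end{equation}
after replacing $p$ by $-p$ throughout if necessary. By \cite{BP}, $\mathcal A$ is generated by $y_1=\ell_{(1,0)}$, $y_2=\ell_{(0,1)}$ and $y_3=\ell_{(-1,1)}$, with defining relations
\begin{gather*}
\omega y_iy_{i+1}-\omega^{-1}y_{i+1}y_i=(\omega^2-\omega^{-2})y_{i+2}\qquad(i\in\bbZ/3),\\
\omega y_1y_2y_3=\omega^2y_1^2+\omega^{-2}y_2^2+\omega^2y_3^2-(\omega+\omega^{-1})^2 .
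\end{gather*}
We use the usual representation by difference operators of Askey--Wilson type. Let $Y$ be a formal variable with $YX=\omega^2XY$, and put
\[
a(X)=\frac{\omega X-(\omega X)^{-1}}{X-X^{-1}},\qquad
g_p=(\omega X)^pa(X)\,Y+(\omega/X)^pa(1/X)\,Y^{-1}.
\]
With $n=X+X^{-1}$, direct multiplication gives
\begin{gather*}
ng_p=\omega^{-1}g_{p+1}+\omega g_{p-1},\qquad g_pn=\omega g_{p+1}+\omega^{-1}g_{p-1},\\
\omega g_{p+1}g_p-\omega^{-1}g_pg_{p+1}=(\omega^2-\omega^{-2})n,\\
g_1g_{-1}=\omega^2n^2+\omega^{-2}g_0^2-(\omega+\omega^{-1})^2 .
\end{gather*}
Hence $\ell_{(1,0)}\mapsto n$ and $\ell_{(p,1)}\mapsto g_p$ define a homomorphism. Let $f_\mu$ be the coefficient of $Y^0$ in the image. Property (i) is immediate. The substitution $Y\mapsto\omega XY$ sends $g_p$ to $g_{p+1}$ and preserves that coefficient. So $f_\mu$ is invariant under $(p,r)\mapsto(p+r,r)$, which gives (ii).

Expand the coefficients in Laurent series at $X=0$. For fixed $|X|<1$, the norm $\|\sum e_{a,b}X^aY^b\|=\sum|e_{a,b}||X|^a$ is submultiplicative. A primitive $v=(p,r)$ with $r\ge2$ is a sum $v'+v''$ with $r',r''\ge1$ and $|\det(v',v'')|=1$. Induction using \eqref{eq:prod} gives $\|\ell_v\|\le\frac12K^r$ for $0\le p\le r$. Together with the invariance above, this proves the bound in (iii).

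For the limit, let $E_v$ be the monomials in $X$ and $\omega^{-1}Y$, normalized so that $E_vE_{v'}=\omega^{-\det(v,v')}E_{v+v'}$. The sums $E_v+E_{-v}$ satisfy \eqref{eq:prod}. Put $d_v(a,b)=ra-pb$. We claim that $\ell_v-E_v-E_{-v}$ involves only monomials $E_{(a,b)}$ with
\[
(a,b)\equiv v\bmod2,\qquad|b|\le r,\qquad d_v(a,b)>0 .
\]
By parity the last condition means $d_v\ge2$. The claim is clear for $r=1$. For the inductive step, let $v^*=(p^*,r^*)$ be one of $v'$, $v''$, $\pm(v'-v'')$, with $1\le r^*<r$. A monomial in the remainder of $\ell_{v^*}$ satisfies
\[
d_v(a,b)=\frac r{r^*}\,d_{v^*}(a,b)+\frac b{r^*}\,d_v(v^*)>2-|d_v(v^*)| .
\]
Now $|d_v(v')|=|d_v(v'')|=1$ and $|d_v(v'-v'')|=2$. So every remainder term produced by \eqref{eq:prod} has $d_v>0$, as claimed. It follows that the coefficient of $Y^0$ in $\ell_v^j$ is $\binom j{j/2}$ plus positive powers of $X$.
\end{proof}

\subsection{Percolation estimates}

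We use the following known results.

\begin{enumerate}
\item[(P1)] The number of disjoint interface segments crossing an annulus has exponential moments of all orders, bounded in terms of the ratio of the radii \cite{Aiz}. The same holds inside any domain with monochromatic boundary. The one-arm and polychromatic two-arm exponents are $5/48$ and $1/4$ \cite{LSW,SW}.
\item[(P2)] Consider the plane, or a simply connected domain whose boundary colors change at finitely many points. The interfaces converge to a conformally invariant limit with the spatial Markov property. The loops are described by CLE$_6$, and an interface started at the boundary begins as an SLE$_6$ \cite{Smirnov,CN06,CN08,GMQ}.
\item[(P3)] Let lattice domains with monochromatic boundary converge to $D\ni x$ in the Carath\'eodory sense. The probability that no interface surrounds $x$, divided by $(2p_\delta)^{1/2}$, tends to $c_0\CR(x,D)^{-5/48}$ for a constant $c_0>0$ \cite{GPS,Camia,CF}.
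\item[(P4)] Let $\rho_1>\rho_2>\cdots$ be the conformal radii at $x$ of the successive CLE$_6$ loops around $x$ in $D$, and let $\rho_0=\CR(x,D)$. The ratios $\rho_{j+1}/\rho_j$ are i.i.d., and $\bbE[(\rho_1/\rho_0)^{\lambda_\mu}]=1/n_\mu$ whenever $\lambda_\mu>-5/48$ \cite{SSW}.
\item[(P5)] In full-plane CLE$_6$, consider for each of $0,1,\infty$ the outermost loop around it that separates it from the other two. Let $R_1,R_2,R_3$ be the conformal radii of these loops at their respective points. Put $\beta=\sqrt{2/3}$, and let $\Upsilon=\Upsilon_\beta$ be the special function of Liouville theory. Then, for $\lambda_{\mu_i}>-5/48$,
\[
\bbE\prod_{i=1}^3R_i^{\lambda_{\mu_i}}=\prod_{i=1}^3\mathsf N(\mu_i)\prod_{\pm,\pm}\Upsilon\Big(\frac{\beta+\beta^{-1}}2+\frac{\mu_1\pm\mu_2\pm\mu_3}{2\beta}\Big).
\]
This is the formula for joint moments of conformal radii in \cite{ACSW}. We will not need the form of the function $\mathsf N$.
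\end{enumerate}

In the next lemma there may be any finite number $k$ of marked points $x_i$, with $k\ge2$ in the plane. A loop in a domain is called peripheral if it surrounds exactly one of them. In the plane it is called peripheral if it separates one of them from the rest.

\begin{lemma}\label{lem:M}
In the setting of (P2), restrict $P^\delta$ to the event that no loop is peripheral, and divide by $(2p_\delta)^{k/2}$. Let $\Theta$ be a function of the isotopy type of the interfaces, with all moments bounded uniformly in $\delta$. Then its integral converges to $\M[\Theta]$, where $\M$ is a finite measure. This measure is conformally covariant with exponent $5/48$ at each $x_i$, and
\begin{equation}\label{eq:M}
\M[\Theta]=\lim_{\nu\uparrow1/2}\bbE\Big[\Theta\prod_ic_0\,n_\nu R_i^{\lambda_\nu}\Big].
\end{equation}
Here $R_i$ is the conformal radius of the outermost peripheral loop around $x_i$.
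\end{lemma}

\begin{proof}
Choose small disjoint smooth neighborhoods $U_i$ of the $x_i$. Reveal every interface that is not contained in some $U_i$, and let $D_i$ be the component of $x_i$ in what remains of $U_i$. The domains $D_i$ carry independent percolations with monochromatic boundary. So (P2) and (P3) give the limit
\[
\M[\Theta]=\bbE\Big[\Theta\,\mathbf 1_{\{\text{no revealed loop is peripheral}\}}\prod_ic_0\CR(x_i,D_i)^{-5/48}\Big],
\]
provided that we have uniform integrability. Let $d_i$ be the distance from $x_i$ to $\partial D_i$. By (P1), the $i$th normalized conditional probability is at most $Kd_i^{-1/8}$. The event $d_i<r$ forces two arms in $U_i$, which has probability at most $Kr^{1/5}$, and these arm events are independent. The product is therefore bounded in $L^{3/2}$.

The limit cannot depend on the $U_i$, so covariance follows from (P2). Applying (P4) in each $D_i$ gives \eqref{eq:M}. A revealed peripheral loop contributes nothing there, since $n_\nu\to0$.
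\end{proof}

By \eqref{eq:M}, $\M$ inherits the Markov property. For the points $0,1$ in the plane it has total mass $1$, by color symmetry and the definition of $p_\delta$.

\section{Proof of main theorem}

\subsection{The observable}

Fix $\mu$ with $\Im\mu>0$. We work first in a lattice half-plane $\{\Im z>-R\}$ containing the $x_i$, with closed boundary sites. A \emph{half-edge} joins the center of a triangle to the midpoint of one of its sides. Given distinct midpoints $z,w,z',w'$, choose a finite set of half-edges having odd degree exactly at these four points. Take its symmetric difference with the percolation interfaces. The result consists of disjoint loops and two paths with ends $z,w,z',w'$. Its law does not depend on the chosen set.

Draw this configuration at height $0$ in $S\times[-1,1]$. Join $z$ to $w$ by a simple arc $\alpha$ at height $1$, and $z'$ to $w'$ by a simple arc $\alpha'$ at height $-1$. Connect the arcs to the configuration by four vertical segments. This produces a link, and we define
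\[
\Psi^\delta(z,w,z',w')=(2p_\delta)^{-2}\,\bbE\big[f_\mu(\text{link})\big].
\]
When the points move, the arcs are dragged along. Thus $\Psi^\delta$ is a multivalued function of the four points.

\begin{lemma}\label{lem:CR}
Let $z_1,z_2,z_3$ be the midpoints of the sides of a triangle, in counterclockwise order and distinct from $w,z',w'$. Then
\[
\Psi^\delta(z_1)+\zeta\Psi^\delta(z_2)+\zeta^2\Psi^\delta(z_3)=0 .
\]
The same holds in $w$. In $z'$ and $w'$ it holds with $\bar\zeta$ in place of $\zeta$.
\end{lemma}

\begin{proof}
As in \cite{KS}, couple the three configurations so that they agree outside the triangle. Call the links $T_1,T_2,T_3$. Either one strand or three strands arrive at the triangle from outside. In the first case the links are isotopic, and $1+\zeta+\zeta^2=0$.

In the second case, $T_k$ is obtained by sending strand $k$ upward and joining the other two. In $T_1$, pull strand $1$ across and above the joined strands before it goes up. This creates one crossing, whose smoothings are $T_2$ and $T_3$. We choose $A\in\{-\zeta^{\pm1}\}$ so that the Kauffman relation reads
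\begin{equation}\label{eq:tripod}
T_1=-\zeta T_2-\zeta^2T_3 .
\end{equation}
For an end that goes down, the crossing is reversed and $A$ is replaced by $A^{-1}$.
\end{proof}

\begin{lemma}\label{lem:equi}
The functions $\Psi^\delta$ are locally bounded and equicontinuous in $z,w,z',w'$, uniformly in $\delta$ and $R$. This holds up to the boundary line. It also holds up to the diagonal $z=w$ when $\alpha$ is the short segment, the value there being that of the observable without the pair $z,w$. The same is true for $z'=w'$.
\end{lemma}

\begin{proof}
Take $\rho$ much smaller than the distances between the eight points $x_i,z,w,z',w'$. Remove their $\rho$-neighborhoods from a large disk. Cover the rest by finitely many small disks whose doubles avoid the $\rho/2$-neighborhoods. Let $N$ be the total number of crossings of the annuli between these disks and their doubles. In each doubled disk the configuration has the law of ordinary interfaces, so $N$ has all exponential moments by (P1).

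Each uncovered region, including the neighborhood of $\infty$, is a disk with at most one marked point. Disjoint arcs in such a disk can be untwisted. So, after an isotopy and the removal of contractible loops, the curves meet $\alpha,\alpha',\ell_1,\ell_\tau$ at most $KN$ times. Smoothing all crossings and using Proposition~\ref{prop:f} gives $|f_\mu(\text{link})|\le K^{N+1}$.

The link is zero in $\mathcal A$ if some $x_i$ is surrounded by a loop inside $B(x_i,\rho/2)$. The event that there is no such loop is independent of $N$, and by (P3) it has probability $O(p_\delta^2)$. This proves boundedness. If $z$ and $w$ are close, we treat them as one marked point and add a bounded number of annuli at scale $|z-w|$ to count the crossings with $\alpha$.

To move $z$ by a distance $\epsilon$, add a short path to the configuration. The class of the link is unchanged unless at least three strands cross the annulus of radii $2\epsilon$ and $\rho$ around $z$. Condition on the path from $z$ until it leaves that annulus. The remaining strands in the disk are the interfaces of a fair coloring in which the sites next to this path are closed. A further crossing therefore requires an open arm, which has probability $O(\epsilon^c)$.

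Similarly, suppose $|z-w|\le\epsilon$. With probability $1-O(\epsilon^c)$, a monochromatic circuit within distance $\rho$ surrounds both points. The path from $z$ to $w$ and the short arc $\alpha$ then form a split unknot, of value $1$. In both cases the Cauchy--Schwarz inequality and the bound above finish the proof.
\end{proof}

The same bound without endpoints, together with Lemma~\ref{lem:M}, shows that $Z^\delta_L\to Z_L$. It also shows that this convergence may be summed against any weights growing at most exponentially in the intersection numbers of $L$ with $\ell_1$ and $\ell_\tau$. In particular $f_\mu(Z)$ is well defined.

\begin{prop}\label{prop:Psi}
The limit $\Psi=\lim_{R\to\infty}\lim_{\delta\to0}\Psi^\delta$ exists and has these properties.
\begin{enumerate}
\item[(i)] It is holomorphic in $(z,w,\bar z',\bar w')$. It extends holomorphically to the diagonals $z=w$ and $z'=w'$ when the arcs are short, and on their intersection it equals $f_\mu(Z)$.
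\item[(ii)] It satisfies $\mathcal B\Psi=0$, where
\[
\mathcal B=\frac32\partial_z^2+\frac{\partial_w}{w-z}+\sum_i\Big(\frac{\partial_{x_i}}{x_i-z}-\frac h{(x_i-z)^2}\Big).
\]
The same holds with $z$ and $w$ exchanged. The conjugate equations hold for $z'$ and $w'$.
\item[(iii)] It is M\"obius covariant, with exponent $5/48$ at the $x_i$ and $0$ at the other points.
\item[(iv)] Let $c$ be a simple loop through $z$ isotopic to $\ell_1$, with $x_1,x_2$ on its left and $\alpha\setminus\{z\}$ on its right. Let $\mathsf P$ denote continuation in $z$ along $c$. Then
\[
e^{-i\pi/3}\,\mathsf P\Psi+e^{i\pi/3}\,\mathsf P^{-1}\Psi=n\Psi .
\]
The same holds for $z'$ with conjugate phases.
\end{enumerate}
\end{prop}

\begin{proof}
Fix $R$. Summing Lemma~\ref{lem:CR} over triangles shows that discrete contour integrals of $\Psi^\delta$ vanish locally. By Lemma~\ref{lem:equi} and Morera's theorem, every subsequential limit is holomorphic in $(z,w,\bar z',\bar w')$ and continuous up to the boundary line.

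When all four points are on that line, the configuration is percolation with alternating boundary colors. Lemma~\ref{lem:M} then identifies the limit. These boundary values determine a holomorphic function, so the limit $\Psi_R$ exists. The convergence holds along any converging sequence of the $x_i$, so $\Psi_R$ is also continuous in them. The link is not affected by the sites outside a large monochromatic circuit. Hence $\Psi_R$ converges locally uniformly as $R\to\infty$.

Statement (i) now follows from Lemma~\ref{lem:equi} and Riemann's removable singularity theorem. Collisions such as $z=z'$ can be ignored. Indeed, $\Psi$ is single-valued around this set, and the set is totally real in the variables $(z,\bar z')$, hence removable.

For (ii), put all four points on the boundary line and explore the interface from $z$ for a short time. By (P2) and Lemma~\ref{lem:M},
\[
\prod_i|g_t'(x_i)|^{5/48}\ \Psi_R\big(W_t,g_t(w),g_t(z'),g_t(w');g_t(x_1),\dots,g_t(x_4)\big)
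\]
is a local martingale. Here $g_t$ is the SLE$_6$ Loewner flow and $W_t$ is its driving point. A continuous function with this property is a distributional solution of the associated equation; see \cite{Dub15,PW}. Writing $y^*=\bar y-2iR$ for reflection in the line, the equation is
\[
\Big[\mathcal B+\frac{\partial_{\bar z'}}{z'^*-z}+\frac{\partial_{\bar w'}}{w'^*-z}+\sum_i\Big(\frac{\partial_{\bar x_i}}{x_i^*-z}-\frac h{(x_i^*-z)^2}\Big)\Big]\Psi_R=0 .
\]
Test the left side against a smooth function of the $x_i$. The result is holomorphic in $(z,w,\bar z',\bar w')$ and has zero boundary values, so the equation also holds at interior points. The reflected terms tend to zero as $R\to\infty$. The other three equations are obtained in the same way.

Near the diagonal, expand a solution of $\mathcal B\Psi=0$ as $\sum_m(z-w)^m\Psi_m$. The equation expresses $\frac12m(3m-1)\Psi_m$ through the earlier coefficients. So \emph{a solution that is holomorphic at $z=w$ and vanishes there is zero}.

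For $j=-1,0,1$, let
\[
L_j=z^{j+1}\partial_z+w^{j+1}\partial_w+\sum_i\big(x_i^{j+1}\partial_{x_i}+(j+1)hx_i^j\big).
\]
One computes
\[
[\mathcal B,L_{-1}]=0,\qquad[\mathcal B,L_0]=2\mathcal B,\qquad[\mathcal B,L_1]=4z\mathcal B+3L_{-1},
\]
and the $L_j$ commute with the conjugate equations. Since $Z$ is M\"obius covariant, $L_j\Psi$ vanishes on the intersection of the two diagonals. Applying the uniqueness statement to both pairs gives $L_j\Psi=0$, successively for $j=-1,0,1$. Together with the conjugate identities, this is (iii).

For (iv), apply \eqref{eq:tripod} just below height $1$. Take strand $1$ to be the vertical segment at $z$, and strands $2,3$ to be the two ends of a copy of $c$. Then $T_1$ is the original link with $\ell_1$ stacked above it. The links $T_2$ and $T_3$ are obtained by dragging $\alpha$ along $c$ and $c^{-1}$, respectively. Now use Proposition~\ref{prop:f}(i) and $-\zeta=e^{-i\pi/3}$.
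\end{proof}

\subsection{Reduction to a heat equation}

By covariance we may take $x_4=\infty$. Let $\theta(u)$ be the odd Jacobi theta function of $\Lambda$, so that $4\pi i\,\partial_\tau\theta=\theta''$. Put $V=-(\log\theta)''$, and consider the equation
\begin{equation}\label{eq:heat}
\frac{8\pi i}3\,\partial_\tau\psi=\partial_u^2\psi+\frac29V\psi .
\end{equation}
Define the M\"obius invariant quantity $G(\mu,\tau)=\Pi^{-1}|\eta(\tau)|^{8/3}f_\mu(Z)$.

\begin{prop}\label{prop:F}
There is a continuous function $F(u,u',\tau)$, defined for $0<\Im u,\Im u'<\frac12\Im\tau$ and holomorphic in $(u,\bar u')$, with these properties.
\begin{enumerate}
\item[(i)] It solves \eqref{eq:heat} in $(u,\tau)$ and the conjugate equation in $(u',\tau)$.
\item[(ii)] $F(u+1)+F(u-1)=nF(u)$, and the same holds in $u'$. Also $F(\tau+2)=F(\tau)$.
\item[(iii)] $u^{-1/3}\bar u'^{-1/3}F\to G(\mu,\tau)$ as $u,u'\to0$.
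\end{enumerate}
It depends holomorphically on $X=e^{i\pi\mu}$.
\end{prop}

\begin{proof}
We first send $w$ to $\infty$. With $x_4=\infty$, covariance says that $\Psi$ is translation invariant and homogeneous of degree $-2h$ in the holomorphic variables $z,w,x_1,x_2,x_3$. Let $z,w$ and $\alpha$ lie near $\infty$. For fixed $s=z/w$ the function $\Psi$ is single-valued in $z$, so $\Psi=\sum_{k\in\bbZ}z^{-k}g_k(s)$. Expand the equation for $w$ in powers of $1/w$ and use the two invariances. With $\vartheta=s\partial_s$, this gives
\begin{equation}\label{eq:gk}
\Big[\frac32\vartheta^2-\frac12\vartheta-h-\frac s{1-s}(\vartheta-k)\Big]g_k=\sum_{l\ge1}s^l\sum_{i=1}^3\big(x_i^{l+1}\partial_{x_i}+(l+1)hx_i^l\big)g_{k-l}.
\end{equation}
Each $g_k$ is holomorphic at $s=1$, and $g_k(1)=0$ for $k\ne0$. Induction on the Taylor coefficients at $s=1$ shows that $g_k=0$ for $k<0$. Then
\[
g_0=s^{-1/12}\,{}_2F_1\big(-\tfrac16,\tfrac13;\tfrac23;1-s\big)\,\Psi|_{z=w}.
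\]
The exponents of \eqref{eq:gk} at $s=0$ are $-\frac1{12}$ and $\frac5{12}$. By induction on $k$, each $g_k$ is a combination of $s^{-1/12}$ and $s^{5/12}$ with coefficients holomorphic in $|s|<1$. Therefore
\[
\Phi(z):=\lim_{w\to\infty}w^{-1/12}\Psi=z^{-1/12}\big(\kappa\,\Psi|_{z=w}+O(1/z)\big),\qquad\kappa=\frac{\Gamma(\frac23)\Gamma(\frac12)}{\Gamma(\frac56)\Gamma(\frac13)}\ne0 .
\]
This coefficient can be written as a contour integral in $w$, so it continues analytically in $z$ along every path in $S$. It satisfies Proposition~\ref{prop:Psi}(iv), and the equation $\mathcal B\Phi=0$ with the $w$ and $x_4$ terms omitted. It is translation invariant and homogeneous of degree $-2h-\frac1{12}=-\frac3{16}$. We treat $w'$ in the same way and keep the name $\Phi$.

Next let $Q=\prod_{i\le3}(z-x_i)$ and $\chi=Q^{1/12}\Phi$. Then $\chi$ has degree $\frac1{16}$, and
\[
\frac32Q\,\partial_z^2\chi-\frac14Q'\partial_z\chi+\frac{Q''}{96}\chi-\sum_i\frac Q{z-x_i}\,\partial_{x_i}\chi=0 .
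\]
When $\sum x_i=0$, we have $Q''=6z$ and $Q/(z-x_i)=z^2+x_iz+x_i^2+\sum_{j<k}x_jx_k$. The two invariances then turn the equation into
\begin{equation}\label{eq:chi}
\frac32Q\,\partial_z^2\chi+\frac34Q'\partial_z\chi=\Big(z^2\partial_z+\sum_ix_i^2\partial_{x_i}\Big)\chi .
\end{equation}
On $\sum x_i=0$, the vector field on the right annihilates $\Delta=\prod_{i<j\le3}(x_i-x_j)$. So the affine invariant function $\chi_0=\Delta^{-1/48}\chi$ also satisfies \eqref{eq:chi}.

Now let $z=\wp(u)$, and let the $x_i$ be the values of $\wp$ at the half-periods. The operator on the left of \eqref{eq:chi} becomes $\frac38\partial_u^2$. The heat equation for $\theta$ gives
\[
\pi i\,\partial_\tau\wp=\wp^2+\frac{\theta'}{2\theta}\,\wp'+a(\tau)\wp+b(\tau)
\]
for some functions $a$ and $b$. On affine invariant functions, the vector field in \eqref{eq:chi} therefore equals $\pi i\,\partial_\tau-\frac{\theta'}{2\theta}\partial_u$. Thus
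\[
\frac{8\pi i}3\,\partial_\tau\chi_0=\partial_u^2\chi_0+\frac43\,\frac{\theta'}\theta\,\partial_u\chi_0 .
\]
Since $\theta^{2/3}$ solves \eqref{eq:heat}, so does $\theta^{2/3}\chi_0$. Put $J(u)=\theta^{2/3}Q^{1/12}\Delta^{-1/48}$, and let $F$ be a constant multiple of $J(u)\overline{J(u')}\,\Phi$. This proves (i).

As $u$ moves to $u+1$, the point $z$ runs once around $x_1,x_2$, keeping them on its left. The factor $Q^{1/12}$ gains $e^{i\pi/3}$ and $\theta^{2/3}$ gains $e^{-2\pi i/3}$. So Proposition~\ref{prop:Psi}(iv) becomes the recurrence in (ii). The motion from $\tau$ to $\tau+2$ is a Dehn twist along $\ell_1$, which can be supported near $x_1,x_2$ and away from the arcs. It preserves $f_\mu$, and the phases gained by $J$ and $\bar J$ cancel. This proves (ii).

Finally, $\theta'(0)$ and $\Delta$ are constant multiples of $\eta^3$ and $\eta^{12}$. The limit in (iii) is thus a fixed nonzero multiple of $|\eta|^{7/2}f_\mu(Z)$. So is $G=|\Delta|^{5/72}|\eta|^{8/3}f_\mu(Z)$, and we choose the constant in $F$ accordingly.
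\end{proof}

\subsection{Proof of main theorems}

Two lemmas remain. They are proved in Sections~\ref{sec:heat} and~\ref{sec:constant}.

\begin{lemma}\label{lem:expand}
For each $t>0$ there are a $y$ and a holomorphic function $\tilde C$ on $\{\Im\mu\ge y\}$ such that, for $\Im\tau\ge t$,
\[
G(\mu,\tau)=\sum_{m\in\bbZ}\tilde C(\mu+2m)\,B(\mu+2m,\tau).
\]
The series converges absolutely, locally uniformly in $\mu$. If $\mu$ is purely imaginary, then $q^{-3\mu^2/4}G\to\tilde C(\mu)$ as $q\downarrow0$.
\end{lemma}

\begin{lemma}\label{lem:constant}
Let $\mu$ be purely imaginary, and let the four points be $0,x,1,\infty$. If $x^{\lambda+5/24}f_\mu(Z)$ converges as $x\downarrow0$, then its limit is $16^{2/9-3\mu^2/4}\,C(\mu)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
As $q\downarrow0$ we have $x\sim16q$, $\eta\sim q^{1/12}$ and $\Pi\sim x^{-5/72}$. For imaginary $\mu$, Lemma~\ref{lem:expand} therefore gives
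\[
f_\mu(Z)\sim16^{2/9-3\mu^2/4}\,\tilde C(\mu)\,x^{-\lambda-5/24}.
\]
By Lemma~\ref{lem:constant}, $\tilde C=C$ on the imaginary axis, and hence everywhere.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:crossing}]
We compare the coefficients of $X^{-k}$ on the two sides of Theorem~\ref{thm:general}. On the right, multiply by $\frac12e^{i\pi k\mu}$ and integrate over $-1\le\Re\mu\le1$. The result is $\frac12\Pi\,I_k(\tau)$. On the left, $\ell_1^j$ contributes $(X+X^{-1})^j$. By Proposition~\ref{prop:f}(iii), the other laminations contribute no negative powers. Any primitive $\gamma$ can play the role of $1$, so
\begin{equation}\label{eq:Ik}
\begin{aligned}
\tfrac12\Pi\,I_k(\tau_\gamma)&=\sum_{j\ge k}\binom j{(j+k)/2}Z_{\ell_\gamma^j}\qquad(k\ge1),\\
\tfrac12\Pi\,I_0(\tau_\gamma)&=Z_\emptyset+\sum_{\pm\gamma'}\sum_{j\ge1}\binom j{j/2}Z_{\ell^j_{\gamma'}} .
\end{aligned}
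\end{equation}
The second right-hand side does not depend on $\gamma$. This proves Theorem~\ref{thm:crossing}.

All terms in \eqref{eq:Ik} are nonnegative, and $\sum2^jZ_{\ell^j_\gamma}<\infty$, so we may sum freely. For even $j\ge2$, the binomial theorem gives
\[
\sum_{k\in\bbZ}(-1)^k\binom j{j/2+k}=0,\qquad\sum_{k\in\bbZ}\cos\frac{2\pi k}3\binom j{j/2+k}=1 .
\]
The right-hand sides in Theorem~\ref{thm:main} therefore equal
\[
2Z_\emptyset\qquad\text{and}\qquad2\sum_{\pm\gamma\in1+2\Lambda}\ \sum_{j=2,4,\dots}Z_{\ell_\gamma^j}.
\]
Two sites lie in the same cluster exactly when no interface separates them. They have the same color exactly when an even number of interfaces do. Given the interfaces, $x_1$ is open with probability $\frac12$. Since $Z^\delta$ was normalized by $(2p_\delta)^2$, the two expressions above are the required limits.
\end{proof}

\section{Solving the heat equation}\label{sec:heat}

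Fix $t\in(0,1)$ and a small $\epsilon\in(0,t/4)$, to be chosen in terms of $t$. We prove Lemma~\ref{lem:expand} for $\Im\tau\ge3t$. Write $\mu_m=\mu+2m$, $\xi=e^{2\pi iu}$ and $\tilde\xi=q^2/\xi$. In the strip $0<\Im u<\Im\tau$,
\[
V=-4\pi^2\sum_{m\ge1}\frac{m(\xi^m+\tilde\xi^m)}{1-(\xi\tilde\xi)^m}.
\]
So \eqref{eq:rec} says exactly that
\[
\psi_\mu=e^{i\pi\mu u}q^{3\mu^2/8}\phi_\mu,\qquad\phi_\mu=\sum_{a,b\ge0}c_{a,b}\,\xi^a\tilde\xi^b,
\]
is a formal solution of \eqref{eq:heat}. Series of this kind are studied in \cite{AL}. The adjoint equation, with $-\partial_\tau$ in place of $\partial_\tau$, has a formal solution $\psi^*_\mu=e^{-i\pi\mu u}q^{-3\mu^2/8}\phi_\mu^*$. Its coefficients obey \eqref{eq:rec} with $(a-b)^2-\mu(a-b)+\frac43b$ on the left.

\begin{lemma}\label{lem:basis}
For $|\Im\mu|$ large, $\phi_\mu$ and $\phi^*_\mu$ converge and are bounded by $2$ on $\{\epsilon/2\le\Im u\le2\epsilon,\ \Im\tau\ge t\}$. A smooth function $g$ on the line $\Im u=\epsilon$ with $g(u+1)=e^{i\pi\mu}g(u)$ has the absolutely convergent expansion
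\[
g=\sum_m\psi_{\mu_m}\int_{i\epsilon}^{i\epsilon+1}\psi^*_{\mu_m}\,g\,du .
\]
\end{lemma}

\begin{proof}
Use the norm $\sum|c_{a,b}|e^{-\pi\epsilon(a+b)}$, in which $V$ is bounded. Write the recursion as $\phi=1+\mathcal K\phi$. Its divisors have modulus at least $|\Im\mu|$ when $a\ne b$, and at least $\frac43$ when $a=b\ge1$. Since $V$ has no monomials with $a=b$, it follows that $\|\mathcal K\|\le K$ and $\|\mathcal K1\|+\|\mathcal K^2\|\le K/|\Im\mu|$. Hence $\|\phi_\mu-1\|\le K/|\Im\mu|$, uniformly in $\Re\mu$. The same holds for $\phi^*_\mu$.

Consider the space of absolutely convergent Fourier series on the line. On it, the map $\xi^m\mapsto\xi^m\phi_{\mu_m}$ is close to the identity, and so is invertible. This gives an expansion of $g$ in the $\psi_{\mu_m}$.

To identify the coefficients, note that $\int\psi^*_{\mu_m}\psi_{\mu_{m'}}du$ does not depend on $\tau$, by integration by parts. Replacing $\tau$ by $\tau+2$ multiplies it by $\exp\big(\frac{3\pi i}4(\mu_{m'}^2-\mu_m^2)\big)$. This factor has modulus different from $1$ unless $m=m'$, so the integral vanishes for $m\ne m'$. For $m=m'$ it equals $1$, as one sees by letting $q\to0$.
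\end{proof}

\begin{lemma}\label{lem:block}
Let $\epsilon$ be small, $|\Im\mu|$ large, and $\Im\tau\ge3t$. Then $\psi_\mu$ continues analytically to a neighborhood of the segment $(0,i\epsilon]$, and there
\begin{equation}\label{eq:side}
|u^{-1/3}\psi_\mu(u,\tau)|\le Ke^{K|\mu|+\frac{3\pi}8t|\mu|^2}\,\big|q^{3\mu^2/8}\big| .
\end{equation}
The series \eqref{eq:H} converges, and
\[
\lim_{u\to0}u^{-1/3}\psi_\mu=\mathsf k(\mu)\,q^{3\mu^2/8}H(\mu,q),
\]
where $\mathsf k(\mu)$ is a nonzero constant times $\Gamma(1+\mu)/\Gamma(\frac23+\mu)$. Moreover $H(-\mu,q)=H(\mu,q)$.
\end{lemma}

\begin{proof}
Write \eqref{eq:heat} as $\psi''+\frac2{9u^2}\psi=\mathcal M\psi$, where $\mathcal M=\frac{8\pi i}3\partial_\tau-\frac29(V-u^{-2})$ has coefficients holomorphic at $u=0$. Put $v=u^{1/3}$. Variation of constants, with $\psi=a_1v+a_2v^2$, gives
\[
\partial_v(a_1,a_2)=9\,(-v^4,v^3)\,\mathcal M(a_1v+a_2v^2).
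\]
This is a linear Cauchy--Kowalevski system with no singularity at $v=0$. Take Cauchy data at $u=i\epsilon$ on the disk of radius $t$ about $\tau$. If $\epsilon$ is small in terms of $t$, the solution extends to $|v|\le2\epsilon^{1/3}$ on the disk of radius $t/2$. It is bounded there by a constant times the data. This proves \eqref{eq:side}.

It follows that $q^{-3\mu^2/8}a_1(0,\tau)$ is a bounded holomorphic function of $q^2$. The coefficient of $q^{2b}$ in $\phi_\mu$ solves an inhomogeneous differential equation with regular singular points at $\xi=0,1,\infty$. Near $\xi=1$ it is a combination of $(1-\xi)^{1/3}$ and $(1-\xi)^{2/3}$ with holomorphic coefficients. By Darboux's method, $a^{4/3}c_{a,b}$ tends to a fixed multiple of the coefficient of $(1-\xi)^{1/3}$. For $b=0$ the function is
\[
(1-\xi)^{1/3}\,{}_2F_1\big(\tfrac13,\tfrac13+\mu;1+\mu;\xi\big),
\]
and Gauss's formula gives $\mathsf k(\mu)$. This proves the statement about the limit.

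For evenness, consider all formal solutions $q^{3\mu^2/8}\sum_{b\ge0}q^{2b}g_b(u)$ on $\Im u>0$. Let $\mathsf X$ act by $u\mapsto u+1$. Let $\mathsf S$ act by continuation to $1-u$ through $(0,1)$, and $\mathsf T=\mathsf S\mathsf X^{-1}$ by continuation to $-u$ through $(-1,0)$. Then $\mathsf S^2=1$. Since $V$ is even, each solution is a combination of $u^{1/3}$ and $u^{2/3}$ with even coefficients. Hence $\mathsf T-\mathsf T^{-1}=i\sqrt3$. These two relations imply that $\mathsf X+\mathsf X^{-1}$ commutes with $\mathsf T$.

The eigenspace of $\mathsf X+\mathsf X^{-1}$ with eigenvalue $n_\mu$ is spanned by $\psi_\mu$ and $\psi_{-\mu}$. Indeed, the lowest order $b$ occurring in an eigenvector must satisfy $\mu^2+\frac{16}3b=\mu_m^2$ for some $m$, and this forces $b=0$. On this plane $\mathsf T$ is not scalar, because both connection coefficients of the hypergeometric function above are nonzero. So some nontrivial combination of $\psi_\mu$ and $\psi_{-\mu}$ has no $u^{1/3}$ part. Since $H(\pm\mu,0)=1$, we get $H(-\mu,q)=H(\mu,q)$.
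\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:expand}]
Put $\tilde\psi_\mu=\overline{\psi_{\bar\mu}}$, which solves the conjugate equation. By Proposition~\ref{prop:F}(ii), $F$ is a sum of four functions with multipliers $e^{\pm i\pi\mu}$ in $u$ and in $u'$. Each is a linear combination of translates of $F$, and so solves both equations. Applying Lemma~\ref{lem:basis} in each variable gives
\[
F=\sum_{\sigma,\sigma'=\pm1}\ \sum_{m,m'}b^{\sigma\sigma'}_{mm'}\ \psi_{\sigma\mu_m}(u,\tau)\,\tilde\psi_{\sigma'\mu_{m'}}(u',\tau).
\]
Each coefficient is an integral of a solution against adjoint solutions. It is therefore annihilated by both $\partial_\tau$ and $\partial_{\bar\tau}$, so it is constant in $\tau$. It is holomorphic in $\mu$. Since $F(\tau+2)=F(\tau)$, the argument at the end of Lemma~\ref{lem:basis} shows that it vanishes unless $m=m'$. Evaluating the integral at $\tau=it$ gives
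\[
|b^{\sigma\sigma'}_{mm}|\le Ke^{3\pi tm^2+K|m|},
\]
locally uniformly in $\mu$.

Now let $\Im\tau\ge3t$, and let $u,u'$ be near $(0,i\epsilon]$. By \eqref{eq:side}, the $m$th term of $u^{-1/3}\bar u'^{-1/3}F$ is at most
\[
K\exp\Big(-\frac{3\pi}4\Re(\mu_m^2)\Im\tau+6\pi tm^2+K|m|\Big).
\]
This is summable. So the expansion continues analytically along the segment, and we may let $u,u'\to0$ term by term. Proposition~\ref{prop:F}(iii) and Lemma~\ref{lem:block} give the required series, with
\[
\tilde C(\mu_m)=\sum_{\sigma,\sigma'}b^{\sigma\sigma'}_{mm}\,\mathsf k(\sigma\mu_m)\,\overline{\mathsf k(\sigma'\bar\mu_m)} .
\]
The right side depends only on $\mu_m$, because $F$ depends only on $e^{i\pi\mu}$. For imaginary $\mu$ we have $\Re\mu_m^2=\mu^2+4m^2$. The bound above then shows that the terms $m\ne0$ are negligible as $q\downarrow0$.
\end{proof}

\section{The structure constant}\label{sec:constant}

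\begin{proof}[Proof of Lemma~\ref{lem:constant}]
Here $n>2$ and $\lambda>0$. Call the limit $C_*$. We indicate the marked points of $\M$ by subscripts and the domain by a superscript. In the notation of (P5), put
\[
M=\M_{0,1}[R_3^\lambda]=\M_{1,\infty}[R_1^\lambda],\qquad M'=\bbE[R_1^\lambda R_3^\lambda].
\]
We will show that $C_*=M^2/M'$ and then evaluate this ratio.

\emph{Two points in a domain.} Let $N$ be the number of loops surrounding both $0$ and $x$. In the unit disk $\mathbb D$, define
\[
\varphi(|x|)=|x|^{\lambda+5/24}\,\M^{\mathbb D}_{0,x}[n^N].
\]
We claim that $\varphi$ is bounded on $(0,\frac1{10}]$. The number of loops that surround both points and meet $B(0,40|x|)$ is at most a sum of boundedly many annulus crossing numbers at scale $|x|$. As in Lemma~\ref{lem:equi}, it follows from (P1) and (P3) that
\begin{equation}\label{eq:local}
\M\big[K^{\text{number of such loops}}\big]=O(|x|^{-5/24}).
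\end{equation}
This holds for every $K$, in the plane and uniformly over domains containing $B(0,10|x|)$.

By (P4), $n^j\rho_j^\lambda$ is a martingale. Under the law tilted by it, $-\log\rho_j$ is a random walk with positive steps of finite mean $\bar m$. The renewal bound for this walk gives $\sum_j\bbE[n^j;\rho_j\ge r]\le Kr^{-\lambda}$. Sum over the last $j$ with $\rho_j\ge40|x|$, taking $j=0$ if there is none, and apply \eqref{eq:local} inside that loop. This proves the claim.

Now let $D\supset B(0,10|x|)$, let $\rho=\CR(0,D)$, and let $g$ map $(D,0)$ conformally to $(\mathbb D,0)$. Covariance and Koebe's distortion theorem give
\begin{equation}\label{eq:disk}
\M^D_{0,x}[n^N]=\rho^\lambda|x|^{-\lambda-5/24}\,\varphi(|g(x)|)\,\big(1+O(|x|/\rho)\big).
\end{equation}
Let $\bar\varphi_T=T^{-1}\int_{e^{-T}}^{1/10}\varphi(r)\,dr/r$. For fixed $D$, the corresponding logarithmic average of $\varphi(|g(x)|)$ is $\bar\varphi_T+o(1)$ as $T\to\infty$.

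\emph{Four points.} The lamination $\ell^j_{p+r\tau}$ forces $2j|r|$ crossings of the annulus $\{\frac14<|z|<\frac12\}$. So by (P1) and Proposition~\ref{prop:f}(iii), the laminations other than $\ell_1^j$ with $j\ge1$ contribute $O(x^{-5/24})$ to $f_\mu(Z)$.

For the rest, condition on the outermost loop separating $0$ from $1$ and $\infty$. By \eqref{eq:local}, the case in which it meets $B(0,10x)$ again contributes $O(x^{-5/24})$. Otherwise this loop contributes a factor $n$, and \eqref{eq:disk} applies inside it. Averaging logarithmically over $x$ and using dominated convergence, we find that $\bar\varphi_T$ has a limit $\bar\varphi$ and that
\begin{equation}\label{eq:first}
C_*=nM\bar\varphi .
\end{equation}

\emph{Three points.} In the plane, list the loops surrounding both $0$ and $1$ from the inside out. Let $r_1=R_3>r_2>\cdots$ be their conformal radii at $\infty$, and put
\[
\Sigma(T)=\M_{0,1}\Big[\sum_jn^jr_j^\lambda\,\mathbf 1_{\{e^{-T}\le r_j\le1\}}\Big].
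\]
Apply (P4) outside the first loop, and then the elementary renewal theorem. This gives $\Sigma(T)/T\to nM/\bar m$.

We can also compute $\Sigma(T)$ by first choosing the loop that is counted. Loops meeting $B(0,10)$ contribute $O(1)$, by \eqref{eq:local}. For the others we use \eqref{eq:disk} with $x=1$. The intensity of the loops around $0$ is scale invariant. It is the product of $dr/r$ and a finite measure $\nu$ on loops having conformal radius $1$ at $\infty$. Such loops have conformal radius $\rho\le1$ at $0$. Hence $\Sigma(T)/T\to n\,\nu[\rho^\lambda]\,\bar\varphi$, and so
\[
\nu[\rho^\lambda]\,\bar\varphi=M/\bar m .
\]
Repeat this computation with the measure $nR_1^\lambda\,d\mathbb P$ in place of $\M_{0,1}$, where $\mathbb P$ is the law of CLE$_6$. The role of $M$ is now played by $nM'$. By optional stopping, the analogue of \eqref{eq:disk} is $\bbE[n^{N+1}\rho_{N+1}^\lambda]=\rho^\lambda$, since $N$ is finite under the tilted law. Thus $\nu[\rho^\lambda]=nM'/\bar m$. We conclude that $\bar\varphi=M/(nM')$, and \eqref{eq:first} gives $C_*=M^2/M'$.

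\emph{Evaluation.} Below, $\propto$ denotes equality up to a factor independent of $\mu$, and an expression containing $\pm$ stands for the product over both signs. Put $U_k=\Upsilon\big(\frac{k\pm3\mu}{6\beta}\big)$. The reflection formula for $\Upsilon$ reads $U_k=U_{10-k}$. By (P5) and \eqref{eq:M},
\[
M\propto\mathsf N(\mu)\,U_2U_5,\qquad M'\propto\mathsf N(\mu)^2\,\Upsilon(\beta\pm\mu/\beta).
\]
The duplication formula for $\Upsilon$ (see \cite{FLNO}) gives
\[
\Upsilon(\beta\pm\mu/\beta)\propto16^{3\mu^2/4}\,U_2U_3U_4U_5 .
\]
With $\mathsf g(x)=\Gamma(x)/\Gamma(1-x)$, the two shift equations for $\Upsilon$ read
\[
U_{k+4}\propto\mathsf g\big(\tfrac k6\pm\tfrac\mu2\big)U_k,\qquad U_{k+6}\propto\mathsf g\big(\tfrac k4\pm\tfrac{3\mu}4\big)U_k .
\]
Use them to compare $U_4=U_6$ with $U_2$, and both $U_3$ and $U_5$ with $U_{-1}$. We obtain
\[
16^{3\mu^2/4}\,\frac{M^2}{M'}\propto\frac{U_2U_5}{U_3U_4}\propto\frac{\mathsf g(-\frac14\pm\frac{3\mu}4)}{\mathsf g(\frac13\pm\frac\mu2)\,\mathsf g(-\frac16\pm\frac\mu2)}\propto\frac{\mathsf g(-\frac14\pm\frac{3\mu}4)}{\mathsf g(-\frac13\pm\mu)}\propto C(\mu).
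\]
This identity holds whenever $\lambda_\mu>-5/48$, so we may fix the constant at $\mu=\frac13$. There $\lambda=0$, so $M=M'=1$, while \eqref{eq:C} gives $C(\frac13)=2^{-5/9}=16^{1/12-2/9}$. Hence $M^2/M'=16^{2/9-3\mu^2/4}\,C(\mu)$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Aiz} M. Aizenman, On the number of incipient spanning clusters, Nuclear Phys. B 485 (1997).
\bibitem{AGGTV} L. Alday, D. Gaiotto, S. Gukov, Y. Tachikawa, and H. Verlinde, Loop and surface operators in $\mathcal N=2$ gauge theory and Liouville modular geometry, JHEP (2010).
\bibitem{ACSW} M. Ang, G. Cai, X. Sun, and B. Wu, Integrability of conformal loop ensemble: imaginary DOZZ formula and beyond, arXiv:2107.01788.
\bibitem{AL} F. Atai and E. Langmann, Series solutions of the non-stationary Heun equation, SIGMA 14 (2018).
\bibitem{BPZ} A. Belavin, A. Polyakov, and A. Zamolodchikov, Infinite conformal symmetry in two-dimensional quantum field theory, Nuclear Phys. B 241 (1984).
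\bibitem{BCL} I. Binder, L. Chayes, and H. K. Lei, On the rate of convergence for critical crossing probabilities, arXiv:1210.1917.
\bibitem{BP} D. Bullock and J. Przytycki, Multiplicative structure of Kauffman bracket skein module quantizations, Proc. Amer. Math. Soc. 128 (2000).
\bibitem{Cai} G. Cai, Boundary four-point connectivities of conformal loop ensembles, arXiv:2603.28161.
\bibitem{Camia} F. Camia, Conformal covariance of connection probabilities and fields in 2D critical percolation, Comm. Pure Appl. Math. 77 (2024).
\bibitem{CF} F. Camia and Y. Feng, Conformally covariant probabilities, operator product expansions, and logarithmic correlations in two-dimensional critical percolation, arXiv:2407.04246.
\bibitem{CN06} F. Camia and C. Newman, Two-dimensional critical percolation: the full scaling limit, Comm. Math. Phys. 268 (2006).
\bibitem{CN08} F. Camia and C. Newman, SLE$_6$ and CLE$_6$ from critical percolation, MSRI Publ. 55 (2008).
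\bibitem{Cardy} J. Cardy, Critical percolation in finite geometries, J. Phys. A 25 (1992).
\bibitem{DV} G. Delfino and J. Viti, On three-point connectivity in two-dimensional percolation, J. Phys. A 44 (2011).
\bibitem{Dub15} J. Dub\'edat, SLE and Virasoro representations: localization, Comm. Math. Phys. 336 (2015).
\bibitem{Dub19} J. Dub\'edat, Double dimers, conformal loop ensembles and isomonodromic deformations, J. Eur. Math. Soc. 21 (2019).
\bibitem{FLNO} V. Fateev, A. Litvinov, A. Neveu, and E. Onofri, A differential equation for a four-point correlation function in Liouville field theory and elliptic conformal blocks, J. Phys. A 42 (2009).
\bibitem{Full} Full conformal field theory of two-dimensional critical loop models, arXiv:2612.13145.
\bibitem{GPS} C. Garban, G. Pete, and O. Schramm, Pivotal, cluster, and interface measures for critical planar percolation, J. Amer. Math. Soc. 26 (2013).
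\bibitem{GMQ} E. Gwynne, J. Miller, and W. Qian, Conformal invariance of CLE$_\kappa$ on the Riemann sphere for $\kappa\in(4,8)$, Int. Math. Res. Not. (2021).
\bibitem{HJS} Y. He, J. Jacobsen, and H. Saleur, Geometrical four-point functions in the two-dimensional critical $Q$-state Potts model: the interchiral conformal bootstrap, JHEP (2020).
\bibitem{ILT} N. Iorgov, O. Lisovyy, and J. Teschner, Isomonodromic tau-functions from Liouville conformal blocks, Comm. Math. Phys. 336 (2015).
\bibitem{JS} J. Jacobsen and H. Saleur, Bootstrap approach to geometrical four-point functions in the two-dimensional critical $Q$-state Potts model, JHEP (2019).
\bibitem{KS} M. Khristoforov and S. Smirnov, Percolation and $O(1)$ loop model, arXiv:2111.15612.
\bibitem{LSW} G. Lawler, O. Schramm, and W. Werner, One-arm exponent for critical 2D percolation, Electron. J. Probab. 7 (2002).
\bibitem{MNW} D. Mendelson, A. Nachmias, and S. Watson, Rate of convergence for Cardy's formula, Comm. Math. Phys. 329 (2014).
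\bibitem{PW} E. Peltola and H. Wu, Global and local multiple SLEs for $\kappa\le4$ and connection probabilities for level lines of GFF, Comm. Math. Phys. 366 (2019).
\bibitem{PRS} M. Picco, S. Ribault, and R. Santachiara, A conformal bootstrap approach to critical percolation in two dimensions, SciPost Phys. 1 (2016).
\bibitem{Pinson} H. Pinson, Critical percolation on the torus, J. Stat. Phys. 75 (1994).
\bibitem{RS} S. Ribault and R. Santachiara, Liouville theory with a central charge less than one, JHEP (2015).
\bibitem{RJS} P. Roux, J. Jacobsen, and H. Saleur, Extended $O(n)$ symmetry and correlation functions of loop models, arXiv:2612.06112.
\bibitem{SSW} O. Schramm, S. Sheffield, and D. Wilson, Conformal radii for conformal loop ensembles, Comm. Math. Phys. 288 (2009).
\bibitem{Smirnov} S. Smirnov, Critical percolation in the plane: conformal invariance, Cardy's formula, scaling limits, C. R. Acad. Sci. Paris 333 (2001).
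\bibitem{SW} S. Smirnov and W. Werner, Critical exponents for two-dimensional percolation, Math. Res. Lett. 8 (2001).
\bibitem{Zam} Al. Zamolodchikov, Conformal symmetry in two-dimensional space: recursion representation of conformal block, Theoret. and Math. Phys. 73 (1987).
\end{thebibliography}

\end{document}
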